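\documentclass[reqno,12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\Tar}{\Theta_{\mathrm{ar}}}
\newcommand{\Tan}{\Theta_{\mathrm{an}}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{Linear independence among the first odd zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
By means of an interpolation determinant built from polygamma functions, we show that five of the 33 numbers $\zeta(5),\zeta(7),\ldots,\zeta(69)$ are, together with $1$, linearly independent over $\Q$, and that at least six of the 33 are irrational. We also give an explicit range containing $m$ such independent values for every $m\ge2$.
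\end{abstract}

\section{Introduction}\label{sec:intro}

One expects $1,\zeta(3),\zeta(5),\ldots$ to be linearly independent over $\Q$, but only a small part of this is proved. The number $\zeta(3)$ is irrational by Ap\'ery's theorem~\cite{ap}, and the odd zeta values span a space of infinite dimension by that of Ball and Rivoal~\cite{br}. As for explicit lists starting at $\zeta(5)$, Rivoal and Zudilin~\cite{rz} showed that two of $\zeta(5),\zeta(7),\ldots,\zeta(69)$ are irrational, and Lai and Zhou~\cite{lz} replaced $69$ with $35$. In September 2026, Fauzan~\cite{fau} proved that $\zeta(5)$ is irrational. Davidson~\cite{dav} gave a second proof, and showed that each of the lists $\zeta(7),\ldots,\zeta(13)$ and $\zeta(15),\ldots,\zeta(41)$ contains an irrational number. (All our lists consist of odd zeta values only.) Thus the list of Rivoal and Zudilin is now known to contain three irrational numbers.

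These arguments do not give linear independence, a limitation already pointed out in~\cite{rz}. In that direction, Fischler and Zudilin~\cite{fz} proved that $1,\zeta(3),\zeta(i),\zeta(j)$ are linearly independent for some odd $i\le139$ and $j\le1961$, and Lai~\cite{lai} proved that $1,\zeta(3),\zeta(i)$ are linearly independent for some odd $i\le75$.

Our main result strengthens the theorem of Rivoal and Zudilin in both respects.

\begin{theo}\label{theo:1}
Five of the \textup{33} numbers $\zeta(5),\zeta(7),\ldots,\zeta(69)$ are, together with $1$, linearly independent over $\Q$. At least six of these \textup{33} numbers are irrational.
\end{theo}

It is a consequence of the next two statements.

\begin{theo}\label{theo:2}
Put $s_2=19$, $s_3=31$, $s_4=47$, $s_5=69$, and $s_m=4m^2-1$ for $m\ge6$. Then for every $m\ge2$,
$$
\dim_\Q\big(\Q+\Q\zeta(5)+\Q\zeta(7)+\cdots+\Q\zeta(s_m)\big)\ge m+1.
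$$
\end{theo}

\begin{theo}\label{theo:3}
Two of $\zeta(7),\zeta(9),\ldots,\zeta(25)$ are, together with $1$, linearly independent over $\Q$. At least five of $\zeta(7),\zeta(9),\ldots,\zeta(69)$ are irrational.
\end{theo}

Indeed, the first half of Theorem~\ref{theo:1} is the case $m=5$ of Theorem~\ref{theo:2}. The second half follows from Theorem~\ref{theo:3} and the irrationality of $\zeta(5)$, which is used nowhere else.

Let us compare these statements with earlier ones. The number of irrational values guaranteed in $\zeta(5),\ldots,\zeta(69)$ goes from three to six. For two values beyond $\zeta(3)$ that are independent together with $1$, the bound $1961$ of~\cite{fz} becomes $19$. For two irrational values beyond $\zeta(5)$, the bound $41$ of~\cite{dav} becomes $25$. Theorem~\ref{theo:2} also provides $\lfloor\frac12\sqrt{s+1}\rfloor$ independent values up to $\zeta(s)$ for every odd $s\ge19$. For large $s$, Fischler~\cite{fis} obtained $0.21\sqrt{s/\log s}$ independent values, and Fischler, Lai, Sprang and Zudilin~\cite{flsz} obtained $2.78\sqrt{s\log\log s/\log s}$ irrational ones. On the other hand, we do not shorten Davidson's list $\zeta(7),\ldots,\zeta(13)$, and we do not prove the irrationality of any new individual value.

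The proof uses an interpolation determinant in the sense of Laurent~\cite{lau}. We take many functions whose Laurent coefficients at the integers involve only rational numbers and odd zeta values, and we combine them with polynomial coefficients. If the zeta values span a small space, the vanishing of such a combination at many integers can be expressed by few rational equations. Their determinant is then too small for its prime factorization.

Several ingredients come from earlier work. Splitting the series according to parity is the half-integer device of Zudilin~\cite{zud}, also used in~\cite{rz}. We get rid of the denominators of harmonic sums by cancelling poles, which is close to what Fischler~\cite{fis} achieves by differentiation. Weighing the divisibility of a large determinant against a logarithmic energy is the principle of~\cite{fau} and of the holonomy bounds of Calegari, Dimitrov and Tang~\cite{cdt}. Our zero estimate is a difference analogue of Shidlovskii's lemma~\cite{shi}; shifts of the variable also serve to prove non-vanishing in~\cite{dav,flsz}.

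The functions and parameters are introduced in \S\ref{sec:not}. A non-zero rational determinant $\Delta_n$ is constructed in \S\ref{sec:con}. We bound it from below in \S\ref{sec:ari} and from above in \S\ref{sec:ana}, and we compare the two bounds in \S\ref{sec:end}.

\section{Notations}\label{sec:not}

Let $5\le u\le s$ and $u\le w_1<\cdots<w_d$ be odd integers, with $d\ge1$. For suitable values of these integers we shall refute the following hypothesis, which is assumed in \S\S\ref{sec:not}--\ref{sec:ana}.

\medskip
\noindent(H) \emph{There are real numbers $\theta_1,\ldots,\theta_d$ such that $\zeta(w)\in\Q+\sum_{i:\,w_i\le w}\Q\theta_i$ for every odd $w$ with $u\le w\le s$.}
\medskip

We fix one such expression for each $\zeta(w)$, and set $\theta_0:=1$, $w_0:=0$. If $1,\zeta(u),\ldots,\zeta(s)$ span a space of dimension at most $d+1$, then (H) holds with $w_i=u+2(i-1)$. To see this, take for $\theta_1,\theta_2,\ldots$ the successive members of the list that are not in the span of their predecessors, and complete with zeros.

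We also fix integers $q\ge1$ and $r\ge u-1$ with $q+r\le s+2$, an integer $L\ge1$, and a rational number $M\ge2$ with $ML\in\Z$. The integer $n$ tends to infinity subject to $Mn\in\Z$, and implied constants may depend on everything except $n$. We put
$$
J:=\Z\cap(-n,n],\qquad J_M:=\Z\cap(-Mn,Mn],
$$
and write $[t^c]$ for the coefficient of $t^c$ in a Laurent expansion at $t=0$.

Let $\chi(\ell):=1$ for $\ell\le0$ and $\chi(\ell):=-1$ for $\ell>0$. For $k\ge2$ and $\varepsilon\in\{0,1\}$, define
$$
S_{k,\varepsilon}(z):=\sum_{\ell\equiv\varepsilon\ (\mathrm{mod}\ 2)}\frac{\chi(\ell)}{(z-\ell)^k}.
$$
We work with the following family $\mathcal F$, each member of which is given a \emph{weight}:
\begin{itemize}
\item the functions $S_{k,\varepsilon}$ for $u-1\le k\le r$ and $\varepsilon\in\{0,1\}$, of weight $k$;
\item the function $S_{u-2,0}+S_{u-2,1}-2\zeta(u-2)$, of weight $u-2$;
\item the constants $\theta_i$ for $0\le i\le d$, of weight $w_i$.
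\end{itemize}
The number of members and the sum of their weights are
$$
\rho:=2(r-u+2)+d+2,\qquad \kappa:=r(r+1)-(u-2)^2+\sum_{i=1}^dw_i.
$$
Let $U$ be the $\Q$-vector space with formal basis $\mathcal F$, and let $\one\in U$ be the basis vector $\theta_0$. The weight of a vector of $U$ is the largest weight of a member of $\mathcal F$ occurring in it. Objects attached to $f\in\mathcal F$ are extended to $f\in U$ by linearity.

Each $f\in\mathcal F$ has the form
$$
f(z)=\text{constant}+\sum_{\ell\in\Z}\chi(\ell)\,\pi_{f,\ell}(z-\ell),
$$
where $\pi_{f,\ell}(t)$ is either $0$ or $t^{-k}$, with $k$ the weight of $f$, and depends on $\ell$ only through its parity. For $j\in\Z$, put
$$
e_j(\ell):=\chi(\ell)-\sgn(j-\ell),\qquad H_{f,j}(z):=\sum_{\ell}e_j(\ell)\,\pi_{f,\ell}(z-\ell)\in\Q(z).
$$
The sum is finite, as $e_j(\ell)=0$ unless $\ell$ lies between $0$ and $j$ inclusive. Near $t=0$ we have
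$$
\sum_{\ell\equiv\varepsilon\ (\mathrm{mod}\ 2)}\frac{\sgn(j-\ell)}{(t+j-\ell)^k}
=2\sum_{\substack{w\ge k\\ w\text{ odd}}}\binom{-k}{w-k}\lambda_w\,\zeta(w)\,t^{w-k},
$$
where $\lambda_w=2^{-w}$ if $j\equiv\varepsilon\pmod2$ and $\lambda_w=1-2^{-w}$ otherwise. Since $q+r\le s+2$, hypothesis (H) therefore gives
\begin{equation}\label{eq:exp}
f(j+t)=H_{f,j}(j+t)+\sum_{i=0}^d\theta_iE_{f,i,j}(t)+O(t^q).
\end{equation}
Here $E_{f,i,j}\in\Q[t]$ has degree less than $q$ and depends on $j$ only through its parity. If $f$ has weight $k$, then $E_{f,i,j}$ contains no monomial $t^c$ with $c<w_i-k$. For $f=\theta_{i'}$ we take $E_{f,i,j}$ to be $1$ if $i=i'$ and $0$ otherwise.

Finally, let $\gamma$ be Euler's constant, and set
\begin{gather*}
\alpha:=dq,\qquad \beta:=Mr,\qquad N:=q+\alpha+\beta,\qquad D:=N/\rho,\\
\Omega:=\frac{(d+1)q^2}2-q\sum_{i=1}^dw_i-\frac{Mr^2}2+D\kappa,\\
V(X):=\sum_{l=1}^X\frac{(1-l/X)^2}{2l}=\frac12\sum_{l=1}^X\frac1l-\frac34+\frac1{4X}\qquad(X=1,2,\ldots).
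\end{gather*}
We always assume that
\begin{equation}\label{eq:std}
D<q\qquad\text{and}\qquad\kappa\ge(u-2)\rho.
\end{equation}

\section{Construction of a non-zero rational determinant}\label{sec:con}

To $P=\sum_{f\in\mathcal F}P_f(z)f\in U[z]:=\Q[z]\otimes U$ we attach the meromorphic function $\Phi_P(z):=\sum_fP_f(z)f(z)$. We consider three kinds of $\Q$-valued linear forms in $P$:
\begin{align*}
A_{\ell,c}(P)&:=[t^{-c}]\sum_fP_f(\ell+t)\,\pi_{f,\ell}(t)&&(\ell\in J_M,\ 1\le c\le r),\\
B_{j,i,c}(P)&:=[t^{c}]\sum_fP_f(j+t)\,E_{f,i,j}(t)&&(j\in J,\ 1\le i\le d,\ 0\le c<q),\\
C_{j,c}(P)&:=[t^{c}]\sum_fP_f(j+t)\big(H_{f,j}(j+t)+E_{f,0,j}(t)\big)&&(j\in J,\ 0\le c<q).
\end{align*}
There are $2n\beta$, $2n\alpha$ and $2nq$ of them respectively. The first index is called the \emph{site} of the form, and the same formulas define forms at any integer site. The forms $A$ describe the poles of $\Phi_P$, and by~\eqref{eq:exp}
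\begin{equation}\label{eq:taylor}
[t^c]\,\Phi_P(j+t)=C_{j,c}(P)+\sum_{i=1}^d\theta_iB_{j,i,c}(P)\qquad(0\le c<q).
\end{equation}

We know nothing about the rational coefficients in (H), so the forms $B$ may be degenerate. For this reason we pass to a well-chosen subspace of $U$. The \emph{type} of a form $A$ or $B$ is its list of indices, with the site taken modulo $2$. Let $W\subset U$ be a subspace containing $\one$, and restrict all forms to $W[z]$. At each of the sites $0$ and $1$, choose a basis of the span of the forms $A$ among these forms, and complete it with forms $B$ to a basis of the span of the forms $A$ and $B$. We say that the chosen types are \emph{retained}. By translation, at every site the retained forms are a basis of the span of the forms $A$ and $B$, and the other forms are combinations of them with bounded coefficients.

Define $\alpha(W)\le\alpha$ and $\beta(W)\le\beta$ so that $2\alpha(W)$ types $B$ and $2\beta(W)/M$ types $A$ are retained. Put $N(W):=q+\alpha(W)+\beta(W)$ and
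$$
D':=\min_{W\ni\one}\frac{N(W)}{\dim W}\le D.
$$

\begin{prop}\label{prop:1}
If $P\in U[z]$ is non-zero and is annihilated by all the forms $A$ with site in $J_M$ and all the forms $B$, $C$ with site in $J$, then $\deg P\ge2nD'-O(1)$.
\end{prop}

\begin{proof}
Let $W$ be the smallest subspace of $U$ such that $\one\in W$ and $P\in W[z]$, and let $m:=\dim W$. Suppose first that $W$ lies in the span of the symbols $\theta_0,\ldots,\theta_d$. Then each coordinate of $P$ vanishes to order $q$ on $J$, so $\deg P\ge2nq\ge2nD'$. We may therefore assume that $W$ contains a vector $g$ with $(\pi_{g,0},\pi_{g,1})\ne(0,0)$.

Put $h_f(z):=-2\pi_{f,0}(z)-2\pi_{f,1}(z+1)$, so that $H_{f,j+2}(z+2)=H_{f,j}(z)+h_f(z)$. Define a semilinear operator $T$ on $\Q(z)\otimes W$ by
$$
(TQ)(z):=Q(z+2)+\Big(\sum_fQ_f(z+2)h_f(z)\Big)\one.
$$
If $Q$ is regular at $j+2$ and $j\notin\{0,-1\}$, then $TQ$ is regular at $j$, and
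\begin{equation}\label{eq:shift}
A_{j,c}(TQ)=A_{j+2,c}(Q),\quad B_{j,i,c}(TQ)=B_{j+2,i,c}(Q),\quad C_{j,c}(TQ)=C_{j+2,c}(Q).
\end{equation}

We claim that $P,TP,\ldots,T^{m-1}P$ are linearly independent over $\Q(z)$. Let $X$ be the $\Q(z)$-span of all the $T^aP$. It is stable under $T$ and is spanned by the first $\dim X$ iterates, so we must show that $\dim X=m$. By the minimality of $W$, the coordinates of $P$ in a basis of $W/\Q\one$ are polynomials that are linearly independent over $\Q$. Their Casorati determinant with step $2$ is thus non-zero, so $X$ maps onto $\Q(z)\otimes(W/\Q\one)$.

Suppose that $\dim X<m$. Then $\one\notin X$, and $g-R\one\in X$ for some $R\in\Q(z)$. Applying $T$ and subtracting, we get
$$
R(z+2)-R(z)=h_g(z).
$$
Add up the polar parts of each side at all the integers of parity $\varepsilon$, each written in its local variable $t$. The left side gives $0$ and the right side gives $-2\pi_{g,\varepsilon}(t)$. This contradicts the choice of $g$ and proves the claim.

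The determinant $\delta(z)$ of $P,TP,\ldots,T^{m-1}P$ in a basis of $W$ is therefore a non-zero rational function. Its denominator divides a fixed polynomial, so it has at most $m\deg P+O(1)$ zeros, counted with multiplicity.

Let $\mathcal O_j\subset\Q(z)$ be the local ring at $j\in\Z$. In $\mathcal O_j\otimes W$, the common kernel of the forms $A$ at the site $j$ is a submodule, because it is defined by the regularity of $\sum_fQ_f(z)\pi_{f,j}(z-j)$ at $j$. Its colength is the number of retained forms $A$ at $j$. On this submodule, the forms $B$ and $C$ at $j$ express that $d+1$ regular functions, which depend $\mathcal O_j$-linearly on $Q$, vanish to order $q$. So the common kernel of all the forms at $j$ is a submodule too. Its colength is $q$ plus the number of retained forms $A$ and $B$ at $j$, since on $\mathcal O_j\one$ the forms $A$, $B$ vanish and the forms $C$ are independent.

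The determinant of $m$ vectors in a submodule of colength $\lambda$ vanishes to order at least $\lambda$. By~\eqref{eq:shift}, this applies to $\delta$ with the second submodule at all but $O(1)$ points of $J$, and with the first one at all but $O(1)$ points of $J_M\setminus J$. Hence
$$
m\deg P\ge2nN(W)-O(1)\ge2nmD'-O(1).\qedhere
$$
\end{proof}

From now on $W$ is a subspace at which the minimum $D'$ is attained; it does not depend on $n$. We write $\rho',\alpha',\beta',N'$ for $\dim W,\alpha(W),\beta(W),N(W)$. Thus $N'=\rho'D'$, and $\rho'\ge2$ because $D'<q$.

Order $\mathcal F$ by increasing weight. Choose a basis of $W$ that contains $\one$ and consists of integer vectors whose last non-zero coordinates are in distinct positions. Every member of $\mathcal F$ other than $\one$ has weight at least $u-2$. Hence the sum $\kappa'$ of the weights of this basis satisfies
\begin{equation}\label{eq:kappa}
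\kappa'\le\kappa-(u-2)(\rho-\rho').
\end{equation}

Next we remove the harmonic denominators from the forms $C$. The function
$$
\Pi_\ell(z):=\sum_fP_f(z)\,\pi_{f,\ell}(z-\ell)-\sum_{b=1}^r\frac{A_{\ell,b}(P)}{(z-\ell)^{b}}
$$
is a polynomial, and it has integer coefficients if the $P_f$ do. Put
$$
C^*_{j,c}(P):=[t^c]\Big(\sum_\ell e_j(\ell)\,\Pi_\ell(j+t)+\sum_fP_f(j+t)E_{f,0,j}(t)\Big).
$$
Then
\begin{equation}\label{eq:star}
C^*_{j,c}=C_{j,c}-\sum_{\ell\ne j}e_j(\ell)\sum_{b=1}^r\binom{-b}{c}\frac{A_{\ell,b}}{(j-\ell)^{b+c}}.
\end{equation}

Let $K:=\lfloor2nD'\rfloor-c_0$, where $c_0$ is a sufficiently large constant. We form a matrix whose $2nN'$ rows are the retained forms $A$ and $B$ and all the forms $C^*$. Its columns are indexed by the vectors $z^a\one$ with $0\le a<K+2$, and by the vectors $z^af$ with $0\le a<K$ and $f\ne\one$ in the basis of $W$. By Proposition~\ref{prop:1} and~\eqref{eq:star}, the columns are linearly independent. Their number is $\rho'K+2=2nN'-O(1)$. Deleting $O(1)$ suitable rows, we obtain a square matrix with determinant
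$$
\Delta_n\in\Q\setminus\{0\}.
$$

\section{Arithmetic of $\Delta_n$}\label{sec:ari}

\begin{prop}\label{prop:2}
Let $\Omega':=\Omega+(w_d-u+\frac32)(\alpha-\alpha')+(r-u+\frac32)(\beta-\beta')$. Then
$$
\frac{\log|\Delta_n|}{2n^2}\ge N'D'(\log n-\log L-\gamma)-\frac{\Omega'}L+\alpha'V(L)+\beta'MV(ML)+o(1).
$$
\end{prop}

\begin{proof}
We estimate $\log|\Delta_n|=\sum_pv_p(\Delta_n)\log p$. The polynomials $E_{f,i,j}$ have a common denominator that does not depend on $n$. We multiply every row by it, which changes $\log|\Delta_n|$ by $O(n)$ and makes all the entries integers.

\medskip
\noindent$\bullet$ Primes $p>n/L$. In a given column, the entries in the rows $A$ or $B$ of a given type are the values at their sites of one polynomial with integer coefficients. Taking divided differences within each type, we see that $\Delta_n$ is divisible by the product, over the retained types, of the Vandermonde determinants of the sites. The Vandermonde determinant of $x$ integers is divisible by $\prod_{a<x}a!$, so its $p$-adic valuation is at least
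$$
\sum_{0\le a<x}\lfloor a/p\rfloor=\sum_{l\ge1}\max(x-lp,0).
$$
We have $x=n-O(1)$ for each of the $2\alpha'$ types $B$, and $x=Mn-O(1)$ for each of the $2\beta'/M$ types $A$. The prime number theorem gives
\begin{equation}\label{eq:large}
\sum_{p>n/L}v_p(\Delta_n)\log p\ge2n^2\big(\alpha'V(L)+\beta'MV(ML)+o(1)\big).
\end{equation}

\noindent$\bullet$ Primes $p\le n/L$. Replace $z^a$ with $\binom za$ in every column, and call the new determinant $\widetilde\Delta_n$. Then $\Delta_n=\widetilde\Delta_n\prod a!$, the product being over the columns. Let $\mathfrak d$ be the least common multiple of the integers up to $\max(K+2,2n)$. The identities
$$
\binom{j+t}a=\sum_{b=0}^a\binom j{a-b}\binom tb,\qquad
\binom tb=(-1)^{b-1}\frac tb\prod_{l=1}^{b-1}\Big(1-\frac tl\Big)\quad(b\ge1)
$$
show that $\mathfrak d^{\,c}[t^c]\binom{j+t}a\in\Z$ for $j\in\Z$, $c\ge0$ and $a<K+2$.

Give the rows $A_{\ell,c}$, $B_{j,i,c}$, $C^*_{j,c}$ the weights $-c$, $c-w_i$, $c$ respectively. Consider an entry of $\widetilde\Delta_n$ in a row of weight $\omega$ and a column $\binom zaf$, where $f$ has weight $k$. This entry is zero if $\omega+k<0$, and it lies in $\mathfrak d^{-\omega-k}\Z$ in all cases. For the rows $A$ and $B$ this follows from the shape of $\pi_{f,\ell}$ and $E_{f,i,j}$. For the rows $C^*$ it follows from~\eqref{eq:star}, because every non-zero difference $j-\ell$ that occurs divides $\mathfrak d$. Hence $\widetilde\Delta_n\in\mathfrak d^{-\Sigma}\Z$, where $\Sigma$ is the sum of the weights of all the rows and columns.

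The weights of all the $2nN$ forms, retained or not, add up to $2n(\Omega-D\kappa-N/2)$. A form $B$ has weight at least $-w_d$, and a form $A$ has weight at least $-r$. The weights of the columns add up to $2nD'\kappa'+O(1)$, and by~\eqref{eq:kappa} and~\eqref{eq:std}
$$
D'\kappa'\le D'\big(\kappa-(u-2)\rho\big)+(u-2)N'\le D\kappa-(u-2)(N-N').
$$
Since $N-N'=(\alpha-\alpha')+(\beta-\beta')$, we find that $\Sigma\le2n(\Omega'-N'/2)+O(1)$. Moreover $\sum_{p\le n/L}v_p(\mathfrak d)\log p=n/L+o(n)$, so
\begin{equation}\label{eq:small}
\sum_{p\le n/L}v_p(\widetilde\Delta_n)\log p\ge-2n^2\Big(\frac{\Omega'-N'/2}L+o(1)\Big).
\end{equation}

It remains to count the factorials. We have $\sum_{a<K}\lfloor a/m\rfloor\ge K^2/(2m)-K/2$ for every integer $m\ge1$. By the prime number theorem, the von Mangoldt function satisfies $\sum_{m\le x}\Lambda(m)\sim x$ and $\sum_{m\le x}\Lambda(m)/m=\log x-\gamma+o(1)$. The primes $p\le n/L$ therefore contribute to $\log\prod a!$ at least
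$$
\rho'\sum_{m\le n/L}\Lambda(m)\Big(\frac{K^2}{2m}-\frac K2\Big)
=2n^2\Big(N'D'\Big(\log\frac nL-\gamma\Big)-\frac{N'}{2L}+o(1)\Big).
$$
Adding this to~\eqref{eq:large} and~\eqref{eq:small} completes the proof.
\end{proof}

\section{Asymptotic upper bound for $\Delta_n$}\label{sec:ana}

All measures in this section are real signed measures on $\mathbb R$ with compact support and bounded density. We use the symmetric bilinear forms
$$
I(\lambda,\mu):=\iint\log|x-y|\,d\lambda(x)\,d\mu(y),\qquad
G(\lambda,\mu):=\sum_{k\ge1\text{ odd}}\frac2k\,c_k(\lambda)c_k(\mu),
$$
where $c_k(\lambda):=\int_{-M}^M\cos\big(k\arcsin\frac xM\big)\,d\lambda(x)$. We abbreviate $I(\lambda,\lambda)$ to $I(\lambda)$ and $G(\lambda,\lambda)$ to $G(\lambda)$. Summing the Fourier series, we get
\begin{equation}\label{eq:green}
G(\lambda)=\frac12\int_{-M}^M\int_{-M}^M\log\left|\frac{\sqrt{M^2-x^2}+\sqrt{M^2-y^2}}{\sqrt{M^2-x^2}-\sqrt{M^2-y^2}}\right|d\lambda(x)\,d\lambda(y).
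\end{equation}
Let $\nu_1$ and $\nu_2$ be the uniform probability measures on $[-1,1]$ and $[-M,M]$. The numbers $I_{ab}:=I(\nu_a,\nu_b)$ are
\begin{gather*}
I_{11}=\log2-\frac32,\qquad I_{22}=\log(2M)-\frac32,\\
I_{12}=\frac{(M+1)^2\log(M+1)-(M-1)^2\log(M-1)}{4M}-\frac32.
\end{gather*}

\begin{lem}\label{lem:1}
$(i)$ If $\lambda$ has total mass $0$, then $I(\lambda)\le-G(\lambda)\le0$.

\medskip
$(ii)$ We have $G(\nu_2)=\pi^2/8$, $G(\nu_1,\nu_2)\le\pi/2$ and
$$
\log M+1.455\le G(\nu_1)\le\log M+\tfrac32.
$$
\end{lem}

\begin{proof}
$(i)$ For a measure of mass $0$ we have the classical formula $-I(\lambda)=\int_0^\infty|\widehat\lambda(\xi)|^2\,d\xi/\xi$, where $\widehat\lambda(\xi)=\int e^{ix\xi}d\lambda(x)$. We use two cases of the Weber--Schafheitlin integrals for the Bessel functions $\mathrm J_k$; see~\cite[\S\S13.41--13.42]{wat}. First, the functions $\sqrt{2k}\,\mathrm J_k(M\xi)$ with $k$ odd are orthonormal for $d\xi/\xi$. Second, for $k$ odd,
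$$
\int_0^\infty\mathrm J_k(M\xi)\cos(x\xi)\,\frac{d\xi}\xi=
\begin{cases}\frac1k\cos\big(k\arcsin\frac xM\big)&\text{if }|x|\le M,\\ 0&\text{if }|x|\ge M.\end{cases}
$$
The assertion is now Bessel's inequality for the real part of $\widehat\lambda$.

$(ii)$ We have $c_1(\nu_2)=\pi/4$, $c_k(\nu_2)=0$ for odd $k\ge3$, and $c_1(\nu_1)\le1$. This gives the first two statements. By~\eqref{eq:green},
$$
G(\nu_1)=\log M+\frac32+\iint\log(1-v)\,d\nu_1\,d\nu_1,\qquad
v:=1-\frac{\sqrt{1-x^2/M^2}+\sqrt{1-y^2/M^2}}2.
$$
The integral is negative and increases with $M$, so it suffices to bound it below when $M=2$. In that case $0\le v\le1-\sqrt3/2$, whence $\log(1-v)\ge-v-v^2/\sqrt3$. With $c:=c_1(\nu_1)=\sqrt3/4+\pi/6$, the mean values of $v$ and $v^2$ are
$$
1-c<0.04339\qquad\text{and}\qquad(1-c)^2+\tfrac12\big(\tfrac{11}{12}-c^2\big)<0.00267.
$$
So the integral is larger than $-0.045$.
\end{proof}

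We shall use twice the following identity, valid for any quadratic form $F$ and any $m>1$:
\begin{equation}\label{eq:quad}
F(x)+\frac{F(y)}{m-1}=\frac{F(x+y)}m+\frac{m-1}mF\Big(x-\frac y{m-1}\Big).
\end{equation}

\begin{prop}\label{prop:3}
Let $\sigma:=q\nu_1$ and $\tau':=\alpha'\nu_1+\beta'\nu_2$. Then
$$
\frac{\log|\Delta_n|}{2n^2}\le N'D'\log n+\frac{I(\sigma+\tau')}{\rho'}-\frac{\rho'-1}{\rho'}\,G\Big(\sigma-\frac{\tau'}{\rho'-1}\Big)+o(1).
$$
\end{prop}

\begin{proof}
We restore the $O(1)$ deleted rows and add the corresponding unit columns. This gives a square matrix of determinant $\pm\Delta_n$ in which all the $2nN'$ rows are present.

\medskip
\noindent$\bullet$ Reduction to series. For $P\in W[z]$ of degree less than $K+2$, let $\Psi_P$ be $\Phi_P$ minus its polar parts at the points of $J_M$. Then
\begin{equation}\label{eq:psi}
\Psi_P(z)=(\text{a polynomial of degree}<K+2)+\sum_{\ell\notin J_M}\chi(\ell)\sum_fP_f(z)\,\pi_{f,\ell}(z-\ell).
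\end{equation}
By~\eqref{eq:taylor} and~\eqref{eq:star}, adding bounded real multiples of the rows $A$ and $B$ turns the row $C^*_{j,c}$ into $[t^c]\Psi_P(j+t)$. We then replace these $2nq$ rows with their linear combinations
$$
\mathcal R_a(P):=\sum_{j\in J}\Res_{z=j}R_a(z)\Psi_P(z),\qquad
R_a(z):=\frac{z^a}{\prod_{j\in J}(z-j)^q}\qquad(0\le a<2nq).
$$
The sum of the residues of $z^bR_a(z)$ is $0$ if $a+b<2nq-1$, and $1$ if $a+b=2nq-1$. Testing both sets of rows on the functions $z^b$ with $b<2nq$, we see that this replacement divides the determinant, up to sign, by the confluent Vandermonde determinant
$$
\mathcal V:=\prod_{j,j'\in J,\ j<j'}(j'-j)^{q^2}.
$$
After these operations the entries of the added columns are at most $e^{O(n\log n)}$.

Put $h:=2nq-K-2$. The columns $z^b\one$ vanish outside the $K+2$ rows $\mathcal R_a$ with $a\ge h$, where they form a block of determinant $\pm1$. We delete these rows and columns. For $a<h$, the residue theorem and~\eqref{eq:psi} give the absolutely convergent series
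\begin{equation}\label{eq:series}
\mathcal R_a(P)=-\sum_{\ell\notin J_M}\chi(\ell)\sum_{c=1}^r\frac{R_a^{(c-1)}(\ell)}{(c-1)!}\,A_{\ell,c}(P).
\end{equation}

Expanding along the added columns, we obtain $|\Delta_n|\le e^{O(n\log n)}\,\mathcal V\,|\Delta^*|$ for some minor $\Delta^*$ of the following shape. Its columns are the $(\rho'-1)K$ vectors $z^af$ with $f\ne\one$. Its rows are all but $O(1)$ of the retained forms $A$ and $B$, together with the $\mathcal R_a$ for $a$ in a set $\mathcal A\subset\{0,\ldots,h-1\}$ with $h-e$ elements, where $e=O(1)$. By~\eqref{eq:series} and the Cauchy--Binet formula,
$$
|\Delta^*|\le\sum_Y|\delta_1(Y)\,\delta_2(Y)|.
$$
Here $Y$ runs over the sets of $h-e$ pairs $(\ell,c)$ with $\ell\notin J_M$ and $1\le c\le r$. The factor $\delta_1(Y)$ is the determinant of the numbers $R_a^{(c-1)}(\ell)/(c-1)!$ for $a\in\mathcal A$ and $(\ell,c)\in Y$. The factor $\delta_2(Y)$ is obtained from $\Delta^*$ by replacing the rows $\mathcal R_a$ with the rows $A_{\ell,c}$ for $(\ell,c)\in Y$.

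\medskip
\noindent$\bullet$ Estimate of one term. To a finite multiset $X$ of integers we attach the sum $\mu_X$ of the Lebesgue measures on the intervals $[x-1,x]$ for $x\in X$. If $X$ and $X'$ have $O(n)$ elements and bounded multiplicities, then
\begin{equation}\label{eq:smear}
\sum_{x\in X}\sum_{x'\in X'}\log(|x-x'|+2)=I(\mu_X,\mu_{X'})+O(n\log n),
\end{equation}
because each pair causes an error $O(1/(1+|x-x'|))$.

Let $\ell_1,\ldots,\ell_{h-e}$ be the sites in $Y$, and let $\mu$ be their measure. It is supported in $\{|x|\ge Mn\}$. Let $\tau_n$ be the measure of the sites of the rows $A$ and $B$ of $\Delta^*$. Let $\sigma_n$ be the measure of the multiset formed by $q$ copies of $J$ with any $e+2$ elements removed. Then $\sigma_n-\mu$ has mass $K$, and $\tau_n+\mu$ has mass $(\rho'-1)K$. Also $\log\mathcal V=\frac12I(\sigma_n)+O(n\log n)$.

By Cauchy's inequality, $|\delta_1(Y)|$ is at most the maximum of $|\det(R_a(z_i))|$ on the torus $|z_i-\ell_i|=1$. Up to sign, $\det(z_i^a)_{a\in\mathcal A}$ is $\prod_{i<i'}(z_i-z_{i'})$ times a Schur polynomial. By the dual Jacobi--Trudi formula, the latter is an $e\times e$ determinant of elementary symmetric functions, so its modulus is at most $e!\prod_i(1+|z_i|)^e$. For large $n$, each of the $e+2$ factors of the denominator of $R_a(z_i)$ left out of $\sigma_n$ has modulus at least $|\ell_i|/3$. Since $|\ell_i-j|\ge n$ for $j\in J$, formula~\eqref{eq:smear} yields
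$$
\log|\delta_1(Y)|\le\tfrac12I(\mu)-I(\mu,\sigma_n)-2\sum_i\log|\ell_i|+O(n\log n).
$$

Each row of $\delta_2(Y)$ is a combination, with bounded coefficients, of $O(1)$ Taylor coefficients at its site of the coordinates of $P$ in the basis of $W$. We expand by multilinearity into $e^{O(n)}$ terms. In a non-zero term, exactly $K$ rows are assigned to each basis vector $f\ne\one$; let $\mu_f$ be the measure of their sites. By Cauchy's inequality and~\eqref{eq:smear}, the block belonging to $f$ has determinant at most $\exp(\frac12I(\mu_f)+O(n\log n))$ in modulus. The measures $\mu_f$ have equal masses and their sum is $\tau_n+\mu$. By Lemma~\ref{lem:1}$(i)$, the form $I$ is concave on measures of a given mass. Therefore
$$
\log|\delta_2(Y)|\le\frac{I(\tau_n+\mu)}{2(\rho'-1)}+O(n\log n).
$$

Putting these estimates together, we get, uniformly in $Y$,
$$
\log\big(\mathcal V\,|\delta_1(Y)\delta_2(Y)|\big)\le\frac12\Big(I(\sigma_n-\mu)+\frac{I(\tau_n+\mu)}{\rho'-1}\Big)-2\sum_i\log|\ell_i|+O(n\log n).
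$$

\noindent$\bullet$ Passage to the limit. For a measure $\lambda$, let $\bar\lambda$ be the image of $\lambda/(2n)$ under $x\mapsto x/n$. Then $I(\lambda)=4n^2I(\bar\lambda)+\lambda(\mathbb R)^2\log n$. We apply~\eqref{eq:quad} with $F=I$, $m=\rho'$, $x=\sigma_n-\mu$ and $y=\tau_n+\mu$. The measure $x-y/(\rho'-1)$ has mass $0$, and $\bar\mu$ vanishes on $(-M,M)$. So Lemma~\ref{lem:1}$(i)$ gives
$$
I(\sigma_n-\mu)+\frac{I(\tau_n+\mu)}{\rho'-1}\le\rho'K^2\log n
+4n^2\bigg(\frac{I(\bar\sigma_n+\bar\tau_n)}{\rho'}-\frac{\rho'-1}{\rho'}\,G\Big(\bar\sigma_n-\frac{\bar\tau_n}{\rho'-1}\Big)\bigg).
$$
The right side does not depend on $Y$, and $\sum_Y\prod_i\ell_i^{-2}\le e^{O(n)}$.

The measures $\bar\sigma_n$ and $\bar\tau_n$ are supported in $[-M,M]$, have uniformly bounded densities, and converge weakly to $\sigma$ and $\tau'$. The kernels of $I$ and $G$ are integrable on $[-M,M]^2$, so the values of $I$ and $G$ converge as well. Since $\rho'K^2=4n^2N'D'+O(n)$, the proposition follows.
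\end{proof}

\section{Proof of Theorems \ref{theo:2} and \ref{theo:3}}\label{sec:end}

We first turn the two bounds into a criterion in which the unknown subspace $W$ no longer appears. Set
$$
x:=q-\frac\alpha{\rho-1},\qquad y:=\frac\beta{\rho-1},\qquad g:=\log M+1.455.
$$
Note that $x>0$, because $D<q$. Define
\begin{align*}
\Tar&:=ND(\log L+\gamma)+\frac\Omega L-\alpha V(L)-\beta MV(ML),\\
\Tan&:=\frac{\rho-1}\rho\,(gx^2-\pi xy)-\frac{(q+\alpha)^2I_{11}+2(q+\alpha)\beta I_{12}+\beta^2I_{22}}\rho,\\
\eta_1&:=D\Big(\log L+\gamma+I_{11}-\frac{\log M+3/2}{\rho-1}\Big)-\frac{w_d-u+3/2}L-V(L),\\
\eta_2&:=D\Big(\log L+\gamma+I_{22}-\frac{\pi^2}{8(\rho-1)}\Big)-\frac{r-u+3/2}L-MV(ML).
\end{align*}

\begin{prop}\label{prop:4}
If \eqref{eq:std} holds, $\eta_1\ge0$, $\eta_2\ge0$ and $\Tar<\Tan$, then \textup{(H)} is false.
\end{prop}

\begin{proof}
Assume (H). Consider the quadratic form
\begin{multline*}
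\mathcal Q(x_0,x_1,x_2):=(\log L+\gamma)(x_0+x_1+x_2)^2\\
+(I+G)\big((x_0+x_1)\nu_1+x_2\nu_2\big)-\frac\rho{\rho-1}\,G(x_1\nu_1+x_2\nu_2).
\end{multline*}
When we compare Propositions~\ref{prop:2} and~\ref{prop:3}, the terms in $\log n$ cancel. We let $n\to\infty$, apply~\eqref{eq:quad} to $G$, and use $\rho'/(\rho'-1)\ge\rho/(\rho-1)$. The result is
\begin{equation}\label{eq:compare}
G(\sigma)\le\frac{\mathcal Q(q,\alpha',\beta')}{\rho'}+\frac{\Omega'}L-\alpha'V(L)-\beta'MV(ML).
\end{equation}

By Lemma~\ref{lem:1}$(i)$, $\mathcal Q\le0$ on the plane $x_0+x_1+x_2=0$. Hence $F:=\mathcal Q/(x_0+x_1+x_2)$ is concave and homogeneous of degree $1$ on the positive octant, and so it is superadditive there. We have
$$
F(0,1,0)=\log L+\gamma+I_{11}-\frac{G(\nu_1)}{\rho-1},\qquad
F(0,0,1)=\log L+\gamma+I_{22}-\frac{G(\nu_2)}{\rho-1}.
$$
Both numbers are positive, by Lemma~\ref{lem:1}$(ii)$ and the assumption $\eta_1,\eta_2\ge0$. Also $F(1,0,0)\ge F(0,1,0)$. Thus $F\ge0$ on the octant, and since $D'\le D$,
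$$
\frac{\mathcal Q(q,\alpha',\beta')}{\rho'}=D'F(q,\alpha',\beta')
\le\frac{\mathcal Q(q,\alpha,\beta)}\rho-D(\alpha-\alpha')F(0,1,0)-D(\beta-\beta')F(0,0,1).
$$
We insert this and the definition of $\Omega'$ into~\eqref{eq:compare}:
$$
G(\sigma)\le\frac{\mathcal Q(q,\alpha,\beta)}\rho+\frac\Omega L-\alpha V(L)-\beta MV(ML)-\eta_1(\alpha-\alpha')-\eta_2(\beta-\beta').
$$
The last two terms may be dropped. Using~\eqref{eq:quad} in the other direction, we are left with
$$
\frac{\rho-1}\rho\,G(x\nu_1-y\nu_2)-\frac{I\big((q+\alpha)\nu_1+\beta\nu_2\big)}\rho\le\Tar.
$$
By Lemma~\ref{lem:1}$(ii)$ the left side is at least $\Tan$, a contradiction.
\end{proof}

\noindent$\bullet$ Numerical cases. We take $M=2$, for which
$$
I_{11}\approx-0.806853,\quad I_{12}\approx-0.264061,\quad I_{22}\approx-0.113706,\quad g\approx2.148147.
$$
Substitution in the formulas above gives the following table. In every line $q+r=s+2$ and \eqref{eq:std} holds, so (H) is false in every line.

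\begin{center}
\footnotesize
\setlength{\tabcolsep}{4.5pt}
\begin{tabular}{c|ccl|ccc|ccc|cc|cc}
line&$u$&$s$&$w_1,\ldots,w_d$&$q$&$r$&$L$&$\rho$&$N$&$\kappa$&$\eta_1>$&$\eta_2>$&$\Tar<$&$\Tan>$\\ \hline
1&5&19&5&13&8&2&13&42&68&0.03&0.4&290&296\\
2&5&31&5, 7&19&14&3&26&85&213&1.1&0.4&699&708\\
3&5&47&5, 7, 9&29&20&4&39&156&432&2.6&1.8&1744&1753\\
4&5&69&5, 7, 9, 11&40&31&6&62&262&1015&4.6&3.2&3447&3468\\
5&7&25&7&16&11&3&15&54&114&1.8&2.4&444&457\\
6&19&69&19, 21&36&35&5&40&178&1011&4.7&4.0&2353&2604\\
7&7&69&7, 19, 21, 23&39&32&5&60&259&1101&1.8&2.0&3242&3299
\end{tabular}
\end{center}

For instance, in line 4 we have $\alpha=160$, $\beta=62$, $\Omega\approx6048.19$, $x=2280/61$ and $y=62/61$, so that
\begin{align*}
\Tar&\approx2622.84+1008.03-82.67-101.98=3446.22,\\
\Tan&\approx2835.23+633.22=3468.45.
\end{align*}

By the remark that follows (H), lines 1--4 prove Theorem~\ref{theo:2} for $2\le m\le5$, and line~5 proves the first half of Theorem~\ref{theo:3}.

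In the same way, line 6 shows that at least three of $\zeta(19),\ldots,\zeta(69)$ are irrational. Suppose that at most four of $\zeta(7),\ldots,\zeta(69)$ are irrational. Let $\theta_2,\theta_3,\theta_4$ be the last three of them, so that their arguments are at least $19$, $21$, $23$ respectively. Let $\theta_1$ be the remaining one, or $0$ if there is none. Then (H) holds with the data of line 7, which is impossible. This completes the proof of Theorem~\ref{theo:3}.

\medskip
\noindent$\bullet$ Case $m\ge6$ of Theorem~\ref{theo:2}. We take
$$
u=5,\quad s=4m^2-1,\quad d=m-1,\quad w_i=2i+3,\quad q=r=2m^2,\quad M=\frac m3,\quad L=3m.
$$
Then $\rho=4m^2+m-5$, $N=4mq/3$ and $0.65m<D<2m/3$. In particular $ND<4q^2/9$, and \eqref{eq:std} holds.

In both $\eta_1$ and $\eta_2$, the factor multiplying $D$ exceeds $\log m+0.8$. Since $0\le V(X)\le\frac12\log X$, we get
\begin{align*}
\eta_1&>0.65m(\log m+0.8)-1-\tfrac12\log(3m)>0,\\
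\eta_2&>0.65m(\log m+0.8)-\tfrac23m-\tfrac13m\log m>0.
\end{align*}

Next, $D<q$ gives
$$
\Omega\le\frac{(m-M)q^2}2+D(q^2+q)\le mq^2+\frac{2mq}3,
$$
so $\Omega/L<0.337q^2$. The potential $\int\log|t-t'|\,d\nu_2(t')$ increases with $|t|$, so $I_{12}\le I_{22}=I_{11}+\log M$. As $q+\alpha=3N/4$, it follows that
\begin{align*}
\Tar+\frac{I\big((q+\alpha)\nu_1+\beta\nu_2\big)}\rho
&\le\frac{4q^2}9\Big(\log(3m)+\gamma+I_{11}+\frac7{16}\log\frac m3\Big)+0.337q^2\\
&<q^2(0.64\log m+0.51).
\end{align*}
On the other hand $g>\log m+0.356$, and
$$
\frac{\rho-1}\rho\,(gx^2-\pi xy)\ge q^2\Big(g\Big(1-\frac{2d+1}\rho\Big)-\frac{\pi M}\rho\Big)
\ge q^2\Big(\frac{11g}{12}-\frac\pi{72}\Big)>q^2(0.91\log m+0.28).
$$
Therefore $\Tan-\Tar>q^2(0.27\log m-0.23)>0$. Proposition~\ref{prop:4} shows that (H) is false, and Theorem~\ref{theo:2} is proved.

\def\refname{Bibliography}
\bigskip
\noindent 2020 \emph{Mathematics Subject Classification}. 11J72, 11M06, 33B15.

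\end{document}
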